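\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\bibpunct{(}{)}{,}{a}{}{;}
\usepackage[margin=2.3cm]{geometry}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Creep of an elastic line \\ in a random energy landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An elastic line in a planar random medium is expected to move by thermally activated jumps between metastable states. The barriers at length $\ell$ should be of order $\ell^{1/3}$, and a small force $F$ should produce a velocity $\exp(-\text{const}\cdot F^{-1/4})$, the creep law. We establish both exponents for the heat bath dynamics of the log-gamma polymer. The logarithm of the time that the infinite line needs to advance a distance $F^{-1/2}$ is of exact order $F^{-1/4}$, and over any larger polynomial distance it is $F^{-1/4+o(1)}$. Without force, a segment of length $\ell$ relaxes in a time whose logarithm is of exact order $\ell^{1/3}$, and the infinite line moves a distance of order $(\log t)^2$ by time $t$.
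\end{abstract}

\section{Introduction and statement of the results}

Consider a particle diffusing in a one-dimensional Brownian energy landscape. A stretch of length $\ell$ contains wells of depth about $\ell^{1/2}$, and the time needed to leave a well is exponential in its depth. Thus at time $t$ the particle has moved only a distance of order $(\log t)^2$ (\citet{SI}, \citet{BR}). Its metastable states are understood in detail. In particular, \citet{CH} determined the law of the depths of the successive wells that it finds.

One of the main reasons for studying this particle is that it is the simplest caricature of a domain wall in a disordered magnet (see \citet{DMF}). A real wall has infinitely many degrees of freedom. It can move one piece at a time, each piece having barriers of its own, and so the size of its barriers cannot be read off from the equilibrium theory. The physical theory, which goes back to \citet{HH}, assumes that they are as large as the fluctuations of the free energy. A piece of length $\ell$ of a line in the plane wanders a distance $\ell^{2/3}$, and its free energy fluctuates by $\ell^{1/3}$. So the \textbf{barrier exponent} should be $1/3$. A force $F$ lowers the energy of such a piece by $F\ell\cdot\ell^{2/3}$, which matches the barrier when $\ell=F^{-3/4}$. This leads to the \textbf{creep law}
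$$\text{velocity}\approx\exp(-\text{const}\cdot F^{-1/4})$$
of \citet{IV} and \citet{NA}. It was derived by renormalization arguments in \citet{CGL}, and it was observed in magnetic films by \citet{LE}. The purpose of this paper is to prove these exponents in a microscopic model.

Let $\LL:=\{(x,y)\in\Z^2: x+y\text{ is even}\}$, and fix $\alpha>0$. The \textbf{environment} is a family $(Y_v)_{v\in\LL}$ of i.i.d.\ random variables such that $1/Y_v$ has the Gamma$(\alpha)$ distribution. A \textbf{line} is a function $h:\Z\to\Z$ with graph in $\LL$ and $|h(x+1)-h(x)|=1$ for all $x$. Under the \textbf{force} $F\ge0$, it has the formal Gibbs weight
$$\prod_x Y_{x,h(x)}\,e^{Fh(x)}.$$
For $F=0$ this is the log-gamma polymer of \citet{SE}. We run the heat bath dynamics. Each $x$ is updated at rate 1. If $h(x-1)=h(x+1)=y$, then $h(x)$ is set to $y+1$ with probability
$$p_{x,y}:=\frac{Y_{x,y+1}e^{F}}{Y_{x,y+1}e^{F}+Y_{x,y-1}e^{-F}},$$
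and to $y-1$ otherwise. If $h(x-1)\ne h(x+1)$, nothing happens. The process $(h_t)_{t\ge0}$ starts from the \textbf{flat line} $h_0$, which takes the values 0 and 1. We write $\PP$ for the joint law of the environment and the dynamics.

If we view the downward steps of the line as particles, then for $F=0$ each particle performs a Sinai walk in a potential of its own, subject to the exclusion rule. Neighboring potentials are built from overlapping sets of weights. The model is therefore a version of the one we started from with infinitely many particles.

Let $\tau(R):=\inf\{t:h_t(0)\ge R\}$. Our main result is the following.

\begin{theorem}[Creep law]\label{creep}
(i) For every $\eps>0$ there are $c_\eps,C_\eps,F_\eps>0$ such that for $0<F\le F_\eps$ and $2\le r\le\exp(F^{-1/20})$,
$$\PP\Big(c_\eps F^{-1/4}\le\log\tau(rF^{-1/2})\le C_\eps F^{-1/4}(\log r)^{9/8}\Big)\ge1-\eps.$$
(ii) There is $c>0$ such that for all small $F>0$,
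$$\limsup_{t\to\infty}\frac{h_t(0)}{t}\le\exp(-cF^{-1/4})\quad\text{a.s.}$$
\end{theorem}

For fixed $r$ the two bounds in (i) are of the same order. For $R=F^{-A}$, with any $A>1/2$, they show that the mean velocity over the distance $R$ is
$$R/\tau(R)=\exp\big(-F^{-1/4+o(1)}\big)\quad\text{in probability, as }F\to0.$$

We do not prove a lower bound for the velocity in the limit $t\to\infty$ at fixed $F$. No such bound can hold for all $\alpha$. Indeed, to pass from $y$ to $y+2$, the height at 0 must wait at least an exponential time of mean $1/p_{0,y+1}$. When $\alpha\le1$ these times have infinite expectation, so $\tau(R)/R\to\infty$ by the ergodic theorem. Whether the bound in (ii) is of the right order when $\alpha$ is large remains open.

We turn to the case $F=0$. For even $\ell$, run the dynamics on $[-\ell,\ell]$ from the flat line, with the two ends frozen. Given the environment, let $T_\ell$ be the first time at which the law of the process is within total variation distance $1/4$ of equilibrium.

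\begin{theorem}[Barrier exponent]\label{barrier}
Let $F=0$. For every $\eps>0$ there are $c_\eps,C_\eps>0$ such that for all large even $\ell$,
$$\PP\big(c_\eps\ell^{1/3}\le\log T_\ell\le C_\eps\ell^{1/3}\big)\ge1-\eps.$$
\end{theorem}

For the infinite line, this gives the same displacement law as for the single particle, although the exponents behind it are different.

\begin{theorem}[Displacement]\label{displacement}
Let $F=0$. There are $c,C>0$ such that for all large $t$,
$$c(\log t)^2\le\EE\max_{s\le t}|h_s(0)|\le C(\log t)^2.$$
\end{theorem}

\subsection{Earlier work and the method of proof}

The value of the barrier exponent has been disputed. \citet{MDK} argued, at zero temperature and on the basis of numerical input, that the barriers lie between $\ell^{1/3}$ and $\ell^{1/3}\sqrt{\log\ell}$. \citet{MG} conjectured the exponent $1/2$ instead. Theorem \ref{barrier} shows that in the present model the exponent is $1/3$, with no logarithmic correction. The rigorous work closest to ours concerns the particle, the equilibrium polymer, and the pinning of interfaces that have no thermal noise (\citet{DDS}). We know of no earlier proof of the creep exponent or of the barrier exponent for a line.

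To show that the line is slow, we find wells in the free energy profile at single columns and assemble them into infinite traps. Looking at such a profile is the idea behind the lower bound of \citet{MDK}. Assembling traps by Lipschitz percolation (\citet{DDGHS}) is the idea of \citet{DDS}. With thermal noise, an infinite trap is broken somewhere immediately, so we must also control how the breaks spread.

To show that the line is not slower than predicted, we prove a weak Poincar\'e inequality, in the sense of \citet{RW}, by a recursion over two overlapping blocks (see \citet{MA}). This is a positive temperature relative of the bisection scheme of \citet{MDK}. We then move the infinite line block by block with the censoring inequality of \citet{PW}. The equilibrium input is a pair of tail bounds from \citet{BSS} and the stationary structure found in \citet{SE}.

Section \ref{landscape} describes the landscape. Theorem \ref{creep}(ii) and Theorem \ref{barrier} are proven in Sections \ref{traps} and \ref{relaxation}, and Theorems \ref{creep}(i) and \ref{displacement} in Sections \ref{creepproof} and \ref{displacementproof}. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $\alpha$ and may change from line to line.

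\section{Description of the energy landscape}\label{landscape}

\subsection{Monotonicity and the tail bound}

We construct the dynamics from independent rate 1 Poisson clocks, one for each column $x$. Every ring carries i.i.d.\ uniform marks $(U_y)_{y\in\Z}$. If $h(x\pm1)=y$, the new value of $h(x)$ is $y+1$ exactly when $U_y\le p_{x,y}$. Two ordered lines driven by the same rings and marks remain ordered. This is obvious at a ring where all four neighboring heights agree, and at any other ring it is forced by the constraint on the slopes. It is still true if the upper line feels larger forces, which may depend on the column.

A \textbf{pair} is a couple $u,v\in\LL$ with $v-u=(n,m)$, $n\ge1$ and $|m|\le n$. It has \textbf{length} $n$ and \textbf{slope} $m/n$, and its \textbf{chord} is the affine function $\bar h$ whose graph passes through $u$ and $v$. Let
$$Z_F(u,v):=\sum_h\prod_{x_u<x\le x_v}Y_{x,h(x)}e^{Fh(x)},\qquad Z:=Z_0,$$
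where the sum is over the paths from $u$ to $v$, and let $Q^F_{u,v}$ be the corresponding probability measure on paths. It is reversible for the dynamics with the ends frozen at $u$ and $v$. Hence it is stochastically increasing in the heights of the ends and in the force at each column. We abbreviate $Q^F_{(-\ell,0),(\ell,0)}$ to $Q^F$.

With $\psi$ the digamma function, the limiting free energy per step in the direction $s\in(-1,1)$ is (\citet{SE})
$$g(s):=\min_{0<\lambda<\alpha}\Big\{-\frac{1+s}2\psi(\lambda)-\frac{1-s}2\psi(\alpha-\lambda)\Big\}.$$
This function is even and smooth, with $g''<0$. Put $f(u,v):=n\,g(m/n)$. We use the following weak form of the upper and lower tail bounds for the point-to-point free energy in \citet{BSS}, whose proofs adapt those of \citet{LS}. For all pairs with $|m/n|\le0.9$ and all $\lambda\ge0$,
\begin{equation}\label{tail}
\PP\big(|\log Z(u,v)-f(u,v)|>\lambda n^{1/3}\big)\le Ce^{-c\lambda}.
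\end{equation}

\subsection{Estimates that hold for all pairs in a box}

Throughout, $\ell$ is a large even integer and $w$ is the least even integer with $w\ge\ell^{2/3}$. The parameter $\Lambda$ is larger than a suitable constant and at most $\ell^{1/10}$. We set
$$D:=\Lambda\ell^{1/3},\qquad\gamma(n):=n^{1/4}\ell^{1/12},\qquad B:=[-\ell,\ell]\times[-\Lambda w,\Lambda w].$$
The function $\gamma$ is the error that we allow at length $n$. It is large enough for a union bound over positions, and yet its sum over a geometric sequence of lengths up to $2\ell$ is at most $C\ell^{1/3}$.

\begin{lemma}\label{uniform}
There is an event $\GG$, with $\PP(\GG)\ge1-Ce^{-c\Lambda}$, on which the following hold.

(i) For every pair in $B$ with $|m/n|\le1/2$, we have $\log Z(u,v)\ge f(u,v)-\Lambda\gamma(n)$.

(ii) Consider a pair in the columns $[-\ell,\ell]$ with at least one end in $B$. If $|s|\le1/2$, $|s|n\le2\Lambda w$ and $d:=m-sn$, then
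$$\log Z(u,v)\le ng(s)+g'(s)d-cd^2/n+\Lambda\gamma(n).$$

(iii) Along every path of $n\le2\ell$ steps that starts in $B$, the sum of the $|\log Y|$ is at most $Cn+D$.
\end{lemma}

\begin{proof}
Part (iii) is a union bound, because $|\log Y|$ has an exponential moment. For the rest we use chaining, as in \citet{BSiS}. Let $B_L:=[-30\ell,30\ell]\times[-Lw,Lw]$ for $L\ge1$.

\medskip
\textsc{Claim}: For $\lambda\ge1$, with probability at least $1-CL^2e^{-c\lambda}$, all pairs in $B_L$ with $|m/n|\le0.8$ satisfy $|\log Z-f|\le C\lambda\gamma(n)$.
\medskip

Fix a large integer $j_0$. Let $G_{j_0}:=\LL$ and $G_j:=2^j\Z\times2^{1+\lfloor2j/3\rfloor}\Z$ for $j>j_0$. These grids are nested. Call a $j$-link a pair of points of $G_j$, lying in a fixed large multiple of $B_L$, with length at most $2^{j+7}$ and $|m/n|\le0.9$. We need only $2^j\le C\ell$, and then there are at most $CL^2(\ell/2^j)^3$ such links. Since $\gamma(2^j)=2^{j/3}(\ell/2^j)^{1/12}$, the bound \eqref{tail} shows that, with the stated probability, $|\log Z-f|\le\lambda\gamma(2^j)$ for all $j$-links and all $j$.

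Pairs of length at most $2^{j_0+7}$ are links. Take a longer pair with $|m/n|\le0.85$, and let $2^{J+3}\le n<2^{J+4}$. For $j_0\le j\le J$, consider the first column of $G_j$ at distance at least $2^{j+1}$ to the right of $u$, and let $p_j$ be the point of $G_j$ in it that is nearest to the chord. Define $q_j$ symmetrically from $v$. If $j_0$ is large, consecutive points of
$$u,\ p_{j_0},\dots,p_J,\ q_J,\dots,q_{j_0},\ v$$
form links. By Taylor's formula, in which the linear terms cancel, the sum of $f$ over these links is at least $f(u,v)-C\sum_{j\le J}2^{j/3}$. Since $Z$ is supermultiplicative, this proves the lower bound. The same proof gives it in any fixed multiple of $B_L$.

For the upper bound, choose $u',v'\in G_J$ nearest to the extended chord, at horizontal distance between $n$ and $2n$ before $u$ and after $v$ respectively. Then $(u',v')$ is a link, and
$$\log Z(u,v)\le\log Z(u',v')-\log Z(u',u)-\log Z(v,v')\le f(u,v)+C\lambda\gamma(n).$$
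The claim is proven.

Apply the claim to all dyadic $L\ge\Lambda$, with $\lambda=\lambda_L:=c_1\Lambda+C_1\log L$, where $c_1$ is small and $C_1$ is large. The total probability of failure is at most $Ce^{-c\Lambda}$, and (i) follows. For (ii), let $v'\in\LL$ be the point nearest to $v+10n(1,s)$ in its column. The pair $(u,v')$ has slope at most $0.8$ in absolute value, and $u,v,v'\in B_L$ for some $L\le C(\Lambda+|d|/w)$. By the claim and the uniform concavity of $g$ on $[-0.8,0.8]$,
$$\log Z(u,v)\le\log Z(u,v')-\log Z(v,v')\le ng(s)+g'(s)d-cd^2/n+C\lambda_L\gamma(n).$$
For any fixed $c'>0$ and large $\Lambda$, we have $C\lambda_L\le\Lambda+c'd^2/w^2$. Since $\gamma(n)/w^2\le C/n$, this gives (ii).
\end{proof}

Let $(u,v)$ be a pair in $B$ with $|m/n|\le1/2$. Let $p$ be a point at vertical distance $d$ from its chord and at horizontal distances $n_1,n_2$ from its ends. Applying (ii) to $(u,p)$ and $(p,v)$, and (i) to $(u,v)$, we get on $\GG$
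\begin{equation}\label{point}
Q^0_{u,v}(h\text{ passes through }p)\le\exp\big(3\Lambda\gamma(n)-cd^2/n_1-cd^2/n_2\big).
\end{equation}

To add the force, we use an elementary fact. Suppose that $|X|\le M$ and $P(M\ge d)\le e^{a-cd^2/n}$ for all $d\ge0$, where $a\ge1$. Then for $\theta\ge0$,
\begin{equation}\label{tilt}
|\log Ee^{\theta X}|\le C(a+\theta^2n),\qquad\frac{E(e^{\theta X};M\ge d)}{Ee^{\theta X}}\le e^{C(a+\theta^2n)-cd^2/(2n)}.
\end{equation}
The upper bound on $Ee^{\theta X}$ is obtained by integrating the tail, the lower bound follows from $P(M\le C\sqrt{an})\ge1/2$, and the last inequality is Cauchy--Schwarz.

\begin{corollary}\label{forced}
Let $K\ge1$ and $0\le F\le K\sqrt\Lambda\,\ell^{-4/3}$. On $\GG$, every pair in $B$ with $|m/n|\le1/2$ satisfies
\begin{gather}
Q^F_{u,v}\big(\max|h-\bar h|\ge d\big)\le\exp\big(C_K\Lambda\gamma(n)-cd^2/n\big)\quad\text{for all }d\ge0,\label{tube}\\
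\Big|\log Z_F(u,v)-f(u,v)-F\sum_{x_u<x\le x_v}\bar h(x)\Big|\le C_K\Lambda\gamma(n).\label{free}
\end{gather}
\end{corollary}

\begin{proof}
For $F=0$, use Lemma \ref{uniform} and sum \eqref{point} over $p$, noting that $\log n\le C\gamma(n)$. In general, apply \eqref{tilt} with $X=n^{-1}\sum(h-\bar h)$, $M=\max|h-\bar h|$ and $\theta=Fn$. Here $\theta^2n=F^2n^3\le CK^2\Lambda\gamma(n)$.
\end{proof}

\subsection{Wells at the middle column}

The next lemma says that a prescribed height at the middle column is, with high probability, far from optimal. It is the source of all the barriers.

\begin{lemma}\label{well}
For every $\eps>0$ there are $\eta,\delta\in(0,1)$ with the following property. Let $\ell$ be large, let $a\in\{0,w\}$, and for even $y$ put
$$\Phi(y):=\log Q^0_{(-\ell,a),(\ell,a)}(h(0)=y).$$
Then, with probability at least $1-\eps$, there is $y'\in[-w,-\eta w)$ such that
$$\Phi(y')\ge\max_{|y|\le\eta w}\Phi(y)+\delta\ell^{1/3}.$$
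\end{lemma}

\begin{proof}
We compare with the stationary polymer of \citet{SE}. Let $\Gamma_\lambda,\Gamma_{\alpha-\lambda}$ be independent gamma variables with the indicated shapes. Let $(W(z))_{z\in2\Z}$ be a two-sided random walk, independent of the environment, with $W(0)=0$ and steps distributed as $\log(\Gamma_\lambda/\Gamma_{\alpha-\lambda})$. Write $Z(z,y)$ for $Z((-\ell,z),(0,y))$, and define
\begin{equation}\label{stationary}
e^{W'(y)}:=\sum_ze^{W(z)}Z(z,y).
\end{equation}
The increments of $W'$ have the same joint law as those of $W$. It is enough to check this across one column, where $e^{W'(y)}=Y_y(e^{W(y-1)}+e^{W(y+1)})$. By the beta-gamma algebra, the variables $a_y:=e^{W(y-1)-W'(y)}$ and $b_y:=e^{W(y+1)-W'(y)}$ are all independent, with laws Gamma$(\alpha-\lambda)$ and Gamma$(\lambda)$ respectively. And $e^{W'(y+2)-W'(y)}=b_y/a_{y+2}$.

Take $\Lambda$ a large constant, and choose $\lambda$ so that $\EE W(z)=10\Lambda\ell^{-1/3}z$. Then $\lambda\to\alpha/2$ as $\ell\to\infty$. By Kolmogorov's inequality on dyadic ranges of $z$, with probability at least $1-C/\Lambda^2$,
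$$|W(z)-\EE W(z)|\le\Lambda(\ell^{1/3}+|z|\ell^{-1/3})\quad\text{for all }z.$$
Assume this and $\GG$, and let $|y|\le w$. By Lemma \ref{uniform}(ii) with $s=0$, each term of \eqref{stationary} with $z<a$ has logarithm at most $\ell g(0)+14D$. By Lemma \ref{uniform}(i), the term $z=2w$ has logarithm at least $\ell g(0)+15D$. There are at most $\ell+1$ nonzero terms, so those with $z\ge a$ carry at least half of the sum.

For $z\ge a$ and $y'<y$, a path from $z$ to $y'$ meets every path from $a$ to $y$. Exchanging their tails gives $Z(a,y)Z(z,y')\le Z(a,y')Z(z,y)$. Multiply by $e^{W(z)}$ and sum over $z\ge a$ to get
$$\frac{Z(a,y)}{Z(a,y')}\le2e^{W'(y)-W'(y')}\qquad(-w\le y'<y\le w).$$
The reflected argument applies to the right half of the path, with an independent walk $W''$. To make the two halves independent, we use for the right half an independent copy of the weights in column 0. With high probability this changes the logarithms by at most $C\log\ell$. Hence, with $S:=W'+W''$,
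$$\Phi(y')-\Phi(y)\ge S(y')-S(y)-C\log\ell\qquad(-w\le y'<y\le w),$$
with probability at least $1-\eps/2$ if $\Lambda$ and $\ell$ are large.

By Donsker's theorem, $\ell^{-1/3}(S(w\,\cdot)-S(0))$ converges on $[-1,1]$ to a nondegenerate Brownian motion with drift. The limit is continuous, it vanishes at 0, and a.s.\ it takes positive values on $[-1,0)$. So for small $\eta,\delta$, with probability greater than $1-\eps/2$, its maximum over $[-1,-2\eta]$ exceeds its maximum over $[-\eta,\eta]$ by more than $2\delta$.
\end{proof}

\subsection{The effect of a dominant force}

When $F\ell^{4/3}$ is large, the force wins over the disorder and the line bulges upward.

\begin{lemma}\label{bulge}
There is a constant $K$ such that, if $K\sqrt\Lambda\le F\ell^{4/3}\le2K\sqrt\Lambda$, then on $\GG$
$$Q^F(h(0)<w)\le e^{-D},\qquad Q^F(h(0)=-w)\ge e^{-CD}.$$
\end{lemma}

\begin{proof}
Once $K$ is fixed, the second bound follows from \eqref{free}. For the first, write $F\ell^{4/3}=k\sqrt\Lambda$, so that $F^2\ell^3=k^2D$. Let $m:=\lfloor\eta\ell\rfloor$ with $\eta>0$ small, and let $\widetilde Q$ be the measure obtained by keeping the force only in the columns $|x|\le m$. It lies stochastically between $Q^0$ and $Q^F$. By \eqref{point}, $\widetilde Q(h(0)<-\Lambda w)\le e^{-2D}$.

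Let $|y|\le\Lambda w$. Under $Q^0$, given $h(0)=y$, the two halves of the path are independent polymers. By \eqref{point}, their largest deviation from their chords over $|x|\le m$ exceeds $d$ with probability at most $e^{CD-cd^2/m}$. So \eqref{tilt} gives
$$\log Q^0\Big(e^{F\sum_{|x|\le m}h(x)}\,\Big|\,h(0)=y\Big)=Fby+O(D+F^2m^3),$$
where $b:=\sum_{|x|\le m}(1-|x|/\ell)\in[m,3m]$. By Lemma \ref{uniform}, $-Cy^2/\ell-CD\le\log Q^0(h(0)=y)\le0$. None of these constants depends on $k$ or $\eta$.

Take an even $y^*$ nearest to $c_1Fm\ell$, with $c_1$ a small constant. Then $y^*\le\Lambda w$ for large $\Lambda$. For $-\Lambda w\le y<w$ we obtain
$$\log\frac{\widetilde Q(h(0)=y^*)}{\widetilde Q(h(0)=y)}\ge\big(c\eta^2k^2-C\eta^3k^2-C\eta k-C\big)D.$$
Choosing first $\eta$ small and then $K$ large makes this at least $2D$. Summing over $y$ finishes the proof.
\end{proof}

\section{The traps. Proof of Theorem \ref{creep}(ii)}\label{traps}

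All our lower bounds on times come from the following estimate.

\begin{proposition}\label{slow}
There are constants $c_0,\delta,C>0$ such that, for all large even $\ell$, $0\le F\le c_0\ell^{-4/3}$, $t\ge1$ and integers $m\ge1$,
$$\PP\Big(\max_{s\le t}h_s(0)\ge Cm\ell^{2/3}\Big)\le C2^{-m}+e^{-t}+\Big(\frac{Ct^2e^{-\delta\ell^{1/3}}}{m^2}\Big)^m.$$
The same bound holds if the line is frozen outside an interval.
\end{proposition}

\subsection{Layers of good boxes}

Let $\Lambda$ be a large constant, and put $H:=\lceil C_1\sqrt\Lambda\,\rceil$ with $C_1$ large. Define
\begin{align*}
\Omega&:=\{\text{paths from }(-\ell,w)\text{ to }(\ell,w)\text{ with }\max|h|\le Hw\text{ and }h(0)\le0\},\\
\partial\Omega&:=\{h\in\Omega:\ h(0)=0\text{ or }\max h\ge Hw-1\}.
\end{align*}
A path can leave $\Omega$ by an upward move only if it belongs to $\partial\Omega$. Let $\mu$ be the measure $Q^F_{(-\ell,w),(\ell,w)}$ conditioned on $\Omega$. We call the box $[-\ell,\ell]\times[-Hw,Hw]$ \textbf{good} if $\mu(\partial\Omega)\le\rho:=e^{-\delta\ell^{1/3}}$. This depends only on the weights in the box.

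\medskip
\textsc{Claim}: For suitable $\delta,c_0$, the box fails to be good with probability $p\le Ce^{-c\Lambda}$.
\medskip

Apply Lemma \ref{well} with $a=w$ and $\eps=e^{-\Lambda}$, and call $2\delta$ the constant that it provides. Assume its conclusion and $\GG$. Under the measure without force, the height $y'$ at column 0 has probability at least $e^{-CD}$, by Lemma \ref{uniform}. By \eqref{tube} and the choice of $H$, the event $\max|h|\ge Hw-1$ is less likely than that by a factor $e^{-\ell^{1/3}}$. The height 0 is less likely by a factor $e^{-2\delta\ell^{1/3}}$. Thus $\mu(\partial\Omega)\le4e^{-2\delta\ell^{1/3}}$ when $F=0$. The force changes the ratio of the weights of two paths in $\Omega$ by a factor at most $e^{4FH\ell w}$, and this is at most $e^{\delta\ell^{1/3}/2}$ if $c_0$ is small. The claim follows.

\medskip

To the site $(j,i)\in\Z^2$ we attach the translate of the box by $(j\ell,iw)$. Every set of $n$ sites contains $n/(CH)$ sites whose boxes are disjoint. Since $H$ is of order $\sqrt\Lambda$, we can fix $\Lambda$ so large that $p^{1/(CH)}$ is as small as we wish.

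Consider walks on the sites that start in $\{i\le0\}$ and take steps $(0,1)$ or $(\pm1,-1)$. An upward step from a good site costs 1, and all other steps are free. Let $i_k(j)$ be the largest $i$ such that $(j,i)$ can be reached at cost less than $k$.

A self-avoiding walk of $n$ steps that ends at height $M\ge4k$ makes at least $(n+M)/2$ upward steps, and $n\ge M$. If its cost is less than $k$, it visits at least $n/2$ bad sites. Counting the walks backward from their end, together with the choices of these sites, we get
\begin{equation}\label{layers}
\PP(i_k(0)\ge M)\le\sum_{M'\ge M}\sum_{n\ge M'}6^np^{n/(CH)}\le C2^{-M}\qquad(M\ge4k).
\end{equation}
So all the $i_k(j)$ are finite. It follows from the definition that $(j,i_k(j))$ is good, and that
$$|i_k(j+1)-i_k(j)|\le1,\qquad i_{k+1}(j)\ge i_k(j)+1,\qquad i_1(j)\ge0.$$
The $k$-th \textbf{layer} consists of the boxes at the sites $(j,i_{k(2H+4)}(j))$, $j\in\Z$. The first layer lies above $h_0$. A box of one layer lies at least $2w$ above each box of the previous layer with which it shares an interior column.

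\subsection{Breaking through the layers}

\begin{proof}[Proof of Proposition \ref{slow}]
In each box $b$ of each layer, we run a process $\xi^b$ on the translate $\Omega_b$ of $\Omega$. It uses the same rings and marks as $h$, but it rejects any move that leaves $\Omega_b$. The initial states are independent, each with the corresponding law $\mu$. Every single update preserves this law, and different layers read different marks.

Call a ring at $x$ a \textbf{contact} for a layer if, just before it, $\xi^b\in\partial\Omega_b$ for some box $b$ of the layer that has $x$ as an interior column. Given the environment and all the ring times, a specified ring is a contact for a specified layer with probability at most $2\rho$. These events are conditionally independent for different layers.

Say that $b$ is \textbf{violated} at $(x,s)$ if $h_s(x)>\xi^b_s(x)$. There are no violations at time 0. We trace a violation back in time, using three observations.

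\begin{enumerate}
\item If $b$ is violated at one of its end columns, then the neighboring box of the same layer is violated there too, and that column is its middle one. This holds because the heights of neighboring boxes differ by at most $w$.
\item A violation at an interior column $x$ is created at a ring at $x$. By monotonicity, either $b$ was violated at $x-1$ or $x+1$ just before this ring, or an upward move of $\xi^b$ was rejected. In the second case the ring is a contact.
\item In that second case, $h(x)$ was above all the boxes of the previous layer that have $x$ as an interior column. So one of them was violated at $x$ before the ring.
\end{enumerate}

Call a \textbf{chain} a sequence of rings with decreasing times in $[0,t]$ that starts in column 0 and in which consecutive columns differ by at most 1. The expected number of chains with $n$ rings is at most $(3t)^n/n!$. So, except with probability $e^{-t}$, every chain has at most $10t$ rings.

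Suppose that $h_s(0)$ is above the box with $j=0$ of the $m$-th layer, for some $s\le t$. By the three observations, there is a chain that contains distinct contacts for the layers $m,m-1,\dots,1$, in this order. If this chain has at most $10t$ rings, then $m\le10t$, and the columns of the contacts can be chosen in at most
$$2^m\binom{\lfloor10t\rfloor+m}{m}\le(Ct/m)^m$$
ways. For given columns, the expected number of ordered $m$-tuples of rings is $t^m/m!$. Hence the probability of this event is at most $e^{-t}+(C\rho t^2/m^2)^m$.

By \eqref{layers}, the top of the box in question is below $Cm\ell^{2/3}$, except with probability $C2^{-m}$. Freezing the line outside an interval amounts to deleting rings, which does not affect the argument.
\end{proof}

\begin{proof}[Proof of Theorem \ref{creep}(ii)]
Let $\ell$ be the largest even integer with $F\le c_0\ell^{-4/3}$. For integer $t$, apply Proposition \ref{slow} with $m=\lceil t\sqrt{2C\rho}\,\rceil$. The bound is summable in $t$. By the Borel--Cantelli lemma, a.s.
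$$\limsup_{t\to\infty}h_t(0)/t\le C\ell^{2/3}\sqrt\rho\le\exp(-cF^{-1/4}).\qedhere$$
\end{proof}

We record one more consequence. For $F=0$ and large $t$, take $\ell^{1/3}$ to be a large constant times $\log t$ in Proposition \ref{slow}. The reflection $y\mapsto-y$ preserves the law of the environment, and $-h_0\le h_0$, so the proposition also bounds downward displacements. Thus
\begin{equation}\label{noforce}
\PP\Big(\max_{s\le t}|h_s(0)|\ge Cm(\log t)^2\Big)\le C2^{-m}+2e^{-t}\qquad(F=0,\ m\ge1).
\end{equation}
By monotonicity in the force, the bound on downward displacements holds for every $F\ge0$.

\section{Relaxation inside a block. Proof of Theorem \ref{barrier}}\label{relaxation}

\subsection{A weak Poincar\'e inequality}

For the dynamics with frozen ends and equilibrium measure $Q$, let $P_t$ be the semigroup. Its Dirichlet form is
$$\mathcal E(\phi)=\sum_xQ\big[\var\big(\phi\mid h(x'),\,x'\ne x\big)\big].$$
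We have no control of the landscape in directions close to the axes. So we prove a Poincar\'e inequality with an additive error, which lets us discard such directions.

\begin{proposition}\label{poincare}
Given $K,A\ge1$, there is $C_*$ with the following property. If $\Lambda\ge C_*$, $\ell$ is large and $0\le F\le K\sqrt\Lambda\,\ell^{-4/3}$, then on $\GG$ every function $\phi$ satisfies
$$\var_{Q^F}(\phi)\le e^{C_*D}\mathcal E(\phi)+e^{-AD}\|\phi\|_\infty^2.$$
\end{proposition}

\begin{proof}
In this proof, $c$ and $C$ may depend on $K$ but not on $A$. Let $b$ be a large constant, to be chosen at the end.

We generate a family of pairs, starting from $((-\ell,0),(\ell,0))$. If a pair $(u,v)$ has length $n>b^2D$, let $x_1,x_2$ be the columns nearest to one third and two thirds of the way from $u$ to $v$. Its \textbf{children} are the pairs $(u,p_2)$ and $(p_1,v)$, where $p_i$ is any point of $\LL$ in column $x_i$ within distance $\sqrt{bDn}$ of the chord.

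The lengths decrease geometrically along a line of descent. So the total change of slope is at most $C/\sqrt b$, and all the ends have height at most $C\sqrt{bD\ell}\le C\sqrt{b\Lambda}\,w$ in absolute value. If $b$ is large, and $\Lambda$ is large in terms of $b$, then Corollary \ref{forced} applies to every pair in the family, and also to every pair $(u,p_1)$, $(p_1,p_2)$, $(p_2,v)$.

Fix a pair of length $n>b^2D$ in the family, and let $Q:=Q^F_{u,v}$. Define
$$V_1:=Q\big[\var(\phi\mid h(x),\,x\ge x_2)\big],\qquad V_2:=Q\big[\var(\phi\mid h(x),\,x\le x_1)\big].$$

\medskip
\textsc{Claim}: It holds
\begin{equation}\label{twoblock}
\var_Q(\phi)\le e^{C\Lambda\gamma(n)}(V_1+V_2)+e^{(C-cb)D}\|\phi\|_\infty^2.
\end{equation}

Let $z=(z_1,z_2):=(h(x_1),h(x_2))$. Call $q$ its law, and put $\bar\phi(z):=Q(\phi\mid z)$. Given $z$, the three pieces of the path are independent, so $Q[\var(\phi\mid z)]\le V_1+V_2$ by the Efron--Stein inequality. By the Markov property, $\bar\phi-Q(\bar\phi\mid z_2)$ is the conditional expectation of $\phi-Q(\phi\mid h(x),x\ge x_2)$ given $z$. Hence $Q[\var(\bar\phi\mid z_2)]\le V_1$, and similarly $Q[\var(\bar\phi\mid z_1)]\le V_2$. It follows that whenever $z,z'$ differ in only one coordinate,
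\begin{equation}\label{edge}
\min\{q(z),q(z')\}\,\big(\bar\phi(z)-\bar\phi(z')\big)^2\le2(V_1+V_2).
\end{equation}

Let $\Sigma$ be the rectangle of those $z$ whose two coordinates are within $\sqrt{bDn}$ of the chord. By \eqref{tube}, $q(\Sigma^c)\le e^{(C-cb)D}$. By \eqref{free}, applied to the three pieces,
$$\log q(z)=U(z)+O(\Lambda\gamma(n))\quad\text{on }\Sigma,$$
where $U$ is the sum of the three terms $f$ and an affine function of $z$. This function is concave. Its gradient is bounded, because $Fn\le1$.

Let $z^*$ maximize $U$ among the lattice points of $\Sigma$. Join any $z\in\Sigma$ to $z^*$ by a lattice path in $\Sigma$ that has at most $Cn$ steps and stays within distance 2 of the straight segment. By concavity, $U\ge U(z)-C$ along this path, and therefore $q\ge e^{-C\Lambda\gamma(n)}q(z)$ there. So \eqref{edge} gives
$$q(z)\big(\bar\phi(z)-\bar\phi(z^*)\big)^2\le Cn^2e^{C\Lambda\gamma(n)}(V_1+V_2).$$
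Sum over $z\in\Sigma$, bound the contribution of $\Sigma^c$ by $4q(\Sigma^c)\|\phi\|^2_\infty$, and absorb the powers of $n$ in the exponential. This bounds $\var(\bar\phi)$ and proves the claim.

\medskip

Each of $V_1,V_2$ is an average of variances under the measures of the children, up to an error $e^{(C-cb)D}\|\phi\|^2_\infty$ that comes from $\Sigma^c$. So we can iterate \eqref{twoblock}. Along any line of descent, the product of the factors $2e^{C\Lambda\gamma(n)}$ is at most $e^{CD}$, with $C$ independent of $b$.

The iteration stops at pairs of length $n\le b^2D$. Such a pair has at most $2^n$ paths, and any two of them are joined by at most $n^2$ moves. By Lemma \ref{uniform}(iii), each path has probability at least $e^{-C(n+D)}$. Hence $\var\le e^{Cb^2D}\mathcal E$ for such a pair. Altogether,
$$\var_{Q^F}(\phi)\le e^{Cb^2D}\mathcal E(\phi)+e^{(C-cb)D}\|\phi\|_\infty^2,$$
and it remains to choose $b$ with $cb-C\ge A$.
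\end{proof}

\begin{corollary}\label{warm}
Given $K,a\ge1$, there is $C_*$ such that, under the assumptions of Proposition \ref{poincare}, on $\GG$ every probability measure $\nu\le e^{aD}Q^F$ satisfies
$$\|\nu P_t-Q^F\|_{TV}\le e^{-D}\quad\text{for all }t\ge e^{C_*D}.$$
\end{corollary}

\begin{proof}
Let $\phi$ be an indicator function and $v(t):=\var_{Q^F}(P_t\phi)$. Since $v'=-2\mathcal E(P_t\phi)$, Proposition \ref{poincare} gives
$$v(t)\le e^{-AD}+\exp(-2te^{-C_*D}).$$
By Cauchy--Schwarz, $|\nu P_t\phi-Q^F\phi|\le e^{aD/2}v(t)^{1/2}$. Take $A=a+3$ and increase $C_*$ by 1.
\end{proof}

\subsection{Starting from the flat line}

\begin{proof}[Proof of Theorem \ref{barrier}]
\textsc{Upper bound}. We first show that, on $\GG$,
\begin{equation}\label{positive}
Q^0(h\ge0)\ge e^{-CD},\qquad Q^0(h\le0)\ge e^{-CD}.
\end{equation}
The two proofs are the same, so we treat the first. Let $n_k:=2^{k+1}\lceil D\rceil$, for all $k\ge0$ with $n_k\le\ell/2$. Let $y_k$ be an even integer nearest to $b\sqrt{\Lambda\gamma(n_k)n_k}$, where $b$ is a large constant. Then $y_k\le\Lambda w$ for large $\Lambda$, and $y_k/n_k\le Cb(D/\ell)^{1/8}$, which is small. Consider the paths that pass through all the points $(\pm(\ell-n_k),y_k)$.

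On each of the two outermost pieces we keep a single nonnegative path. Its weight is at least $e^{n_0g(0)-CD}$, by Lemma \ref{uniform}(iii). Every other piece has length $n$ comparable to some $n_k$, and its ends are at height at least $y_k$. By \eqref{tube}, it stays nonnegative with probability at least $1/2$ if $b$ is large. By Lemma \ref{uniform}(i), its partition function is at least $\exp(ng(0)-Cb^2\Lambda\gamma(n_k))$. These errors sum to at most $CD$, while $Z((-\ell,0),(\ell,0))\le e^{2\ell g(0)+CD}$. This proves \eqref{positive}.

Now run processes $\xi^-\le h\le\xi^+$, started from $Q^0(\,\cdot\mid h\le0)$, from the flat line, and from $Q^0(\,\cdot\mid h\ge0)$ respectively. Let $t\ge e^{C_*D}$. By Corollary \ref{warm}, both $\xi_t^-$ and $\xi_t^+$ are within $e^{-D}$ of equilibrium. The probability that they differ is at most the expectation of $\sum_x(\xi^+_t(x)-\xi^-_t(x))$, hence at most $C\ell^2e^{-D}$. So on $\GG$,
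\begin{equation}\label{flatmix}
\|\delta_{h_0}P_t-Q^0\|_{TV}\le C\ell^2e^{-D}\quad\text{for all }t\ge e^{C_*D}.
\end{equation}
Choosing the constant $\Lambda$ so that $\PP(\GG^c)\le\eps/2$ gives the upper bound.

\medskip
\textsc{Lower bound}. By Lemma \ref{well} with $a=0$, there is $\eta>0$ such that $Q^0(|h(0)|\le\eta w)\le1/8$ with probability at least $1-\eps/4$. Apply Proposition \ref{slow}, and its reflection, at a scale $\ell'$ close to $\eta'\ell$. Choosing first $m$ large and then $\eta'$ small, we get, for $t=e^{\delta(\ell')^{1/3}/4}$ and large $\ell$,
$$\PP\Big(\max_{s\le t}|h_s(0)|>\eta w\Big)\le\eps/8.$$
By Markov's inequality, the conditional probability of this event given the environment is at most $1/2$, except with probability $\eps/4$. In the remaining environments, the distance to equilibrium is at least $3/8$ at all times $s\le t$.
\end{proof}

\section{Proof of Theorem \ref{creep}(i)}\label{creepproof}

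\textsc{Lower bound}. In Proposition \ref{slow}, choose $m$ with $C2^{-m}\le\eps/4$. Let $\ell$ be the largest even integer below $\eta F^{-3/4}$, where $\eta^{4/3}\le c_0$ and $Cm\eta^{2/3}\le2$. With $t=e^{\delta\ell^{1/3}/4}$, we get $\PP(\tau(2F^{-1/2})\le t)\le\eps/2$ for small $F$. This gives the lower bound for all $r\ge2$.

\medskip
\noindent\textsc{Upper bound}. We use the censoring inequality of \citet{PW} in the following form. Consider heat bath updates in a finite monotone system, and an initial law whose density with respect to the stationary measure is decreasing. Then omitting some of the updates from a deterministic sequence makes the final law stochastically smaller.

Let $\Lambda:=\lceil C'_\eps\log r\rceil$ with $C'_\eps$ large. Let $\ell$ be the least even integer with $F\ell^{4/3}\ge K\sqrt\Lambda$, where $K$ comes from Lemma \ref{bulge}. For small $F$, we have $\Lambda\le\ell^{1/10}$ and $w\ge F^{-1/2}$. Put
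$$d:=\Lambda^4w,\qquad N:=\lceil r\rceil+\Lambda^4,\qquad t_0:=e^{C_*D},\qquad t:=Nt_0,$$
with $C_*$ given by Corollary \ref{warm} for the constants in Lemma \ref{bulge}. Then
\begin{equation}\label{time}
\log t\le CD\le C\Lambda^{9/8}F^{-1/4}.
\end{equation}
We will show that $h_t(0)\ge-d+Nw\ge rF^{-1/2}$ with probability at least $1-\eps/2$. Together with \eqref{time}, this proves the upper bound.

We call the columns $j\ell$, $|j|\le N$, the \textbf{pins}. We assume that the translates of $\GG$ by all the vectors $(j\ell,-d+kw)$, with $|j|\le N$ and $0\le k\le N$, occur. This fails with probability at most $CN^2e^{-c\Lambda}$, which is less than $\eps/8$ if $C'_\eps$ is large.

\medskip
\textsc{Step 1: Reduction to a finite system}. By \eqref{time}, $d\ge C\Lambda(\log t)^2$ for any given constant $C$, once $\Lambda$ is large. Apply \eqref{noforce} with $m=\Lambda$ at each pin. Except with probability $\eps/8$, we get
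\begin{equation}\label{floor}
h_s(j\ell)\ge-d\quad\text{for all }|j|\le N\text{ and }s\le t.
\end{equation}
Let $\xi$ be the dynamics on $[-N\ell,N\ell]$ that has its ends frozen at height $-d$ and rejects any move that takes a pin below $-d$. Start it from its stationary measure conditioned on all the pins being at height $-d$. The pieces of $\xi_0$ between consecutive pins are then independent polymers with force $F$. By \eqref{tube}, $\xi_0\le h_0$ except with probability $2Ne^{-D}$. If $\xi_0\le h_0$ and \eqref{floor} holds, then $\xi_s\le h_s$ for all $s\le t$, since a rejected move leaves a pin of $\xi$ at $-d$. So it suffices to bound $\xi_t(0)$ from below.

\medskip
\textsc{Step 2: Censoring}. The initial law of $\xi$ is the stationary measure conditioned on a decreasing event, so the censoring inequality applies. For $k=1,\dots,N$, let
$$J_k:=\{j:\ |j|\le N-k,\ j\equiv N-k\ (\mathrm{mod}\ 2)\}.$$
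During the time interval $[(k-1)t_0,kt_0)$, we keep only the rings in the disjoint blocks $((j-1)\ell,(j+1)\ell)$, $j\in J_k$. This lowers $\xi_t$ stochastically. After this, we stop rejecting moves at the pins, which lowers it further. Call the resulting process $\zeta$.

\medskip
\textsc{Step 3: Raising the pins}. Say that a law is \textbf{pinned} if under it the heights of the pins are deterministic and the pieces between them are independent polymers with force $F$. Lowering some of the pins of a pinned law lowers it stochastically.

\medskip
\textsc{Claim}: Except with probability $2kNe^{-D}$, $\zeta_{kt_0}$ can be coupled to lie above a sample from a pinned law in which the pins in $J_k$ have height $-d+kw$, and the pins between them have height at least $-d+(k-1)w$.
\medskip

This holds for $k=0$, with $J_0$ defined by the same formula. Assume it for $k-1$, and put $y:=-d+(k-1)w$. Each block of the $k$-th round has its two ends in $J_{k-1}$, hence at height $y$. Its middle pin is at height at least $y-w$, and we lower it to $y-w$. The law in the block is now its equilibrium measure conditioned on the height of the middle pin.

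By the second bound in Lemma \ref{bulge}, this law has density at most $e^{CD}$. By Corollary \ref{warm}, after time $t_0$ it is within $e^{-D}$ of equilibrium. By the first bound in Lemma \ref{bulge}, in equilibrium the middle pin is at height at least $y+w$, except with probability $e^{-D}$. We lower it to $y+w$. The blocks evolve independently, and there are at most $N$ of them. This proves the claim.

\medskip

Since $J_N=\{0\}$, we get $\zeta_t(0)\ge-d+Nw$ except with probability $2N^2e^{-D}$. For small $F$, all the probabilities of failure above sum to less than $\eps/2$. \qed

\section{Proof of Theorem \ref{displacement}}\label{displacementproof}

The upper bound follows from \eqref{noforce}. Indeed, $\max_{s\le t}|h_s(0)|$ is at most twice the number of rings in column 0 up to time $t$. So we can sum \eqref{noforce} over $m\le t^2$ and use the Poisson tail for larger values.

For the lower bound, fix a large constant $\Lambda$ with $\PP(\GG)\ge0.9$. Let $\ell$ be the largest even integer with $e^{C_*D}\le t$, where $C_*$ is as in \eqref{flatmix}. Then $w\ge c(\log t)^2$. Let $\eta$ be given by Lemma \ref{well} for $\eps=0.1$. By the reflection symmetry of the environment,
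$$\EE\,Q^0(h(0)>\eta w)\ge0.45-o(1).$$
So, by \eqref{flatmix}, the process on $[-\ell,\ell]$ with frozen ends is above $\eta w$ at column 0 and time $t$ with probability at least $1/3$.

Let $a$ be the largest even integer with $a\le\eta w/2$. Let $\xi$ be the process on $[-\ell,\ell]$ with frozen ends started from $h_0-a$. By translation invariance, $\PP(\xi_t(0)>a)\ge1/3$. If the infinite line satisfies $h_s(\pm\ell)\ge-a$ for all $s\le t$, then $h_t\ge\xi_t$ by monotonicity. Thus, with probability at least $1/3$, the height $|h_s|$ exceeds $a$ at one of the three columns $-\ell,0,\ell$ at some time $s\le t$. The processes at these columns have the same law, so
$$\PP\Big(\max_{s\le t}|h_s(0)|>a\Big)\ge\frac19.$$
Since $a\ge c(\log t)^2$, the theorem follows. \qed

\end{document}
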